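\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Eo}{E^-_{\mathrm{out}}}

\title[Inelastic collisions for the critical wave equation]{On the inelasticity of soliton collisions for the energy critical wave equation in dimensions six and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A collision of solitons is inelastic if it emits radiation. For the energy critical wave equation without symmetry, inelasticity was proved in five dimensions by Martel and Merle, through an exterior energy estimate which is false in even dimensions. We treat all dimensions $N\geq6$. We construct multisolitons with arbitrary distinct velocities and arbitrary scales and signs. We show that they radiate in the opposite time direction whenever there are two solitons, or any number of solitons of the same sign. For the quadratic equation in six dimensions this covers every choice of the parameters. The radiation is detected by a channel of energy estimate for time averages over a dyadic window.
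\end{abstract}

\maketitle

\section{Introduction and results}

We consider, in dimension $N\geq6$ and without symmetry, the focusing energy critical wave equation
\begin{equation}\label{NLW}
\pa_t^2u-\Delta u=F(u),\qquad F(u)=|u|^{p-1}u,\qquad p=\frac{N+2}{N-2},
\end{equation}
for real valued $u$ with $\vec u=(u,\pa_tu)\in\HH=\dot H^1\times L^2(\R^N)$. When $N=6$ we also allow $F(u)=u^2$. The ground state $W(x)=(1+\frac{|x|^2}{N(N-2)})^{1-\frac N2}$ generates the solitons
$$
W_{\ell,\lambda,y}(t,x)=\lambda^{1-\frac N2}\,W\Big(\frac{B_\ell(x-\ell t-y)}{\lambda}\Big),\qquad |\ell|<1,\quad\lambda>0,\quad y\in\R^N,
$$
where the linear map $B_\ell$ multiplies the component along $\ell$ by $\gamma_\ell=(1-|\ell|^2)^{-1/2}$. Throughout the paper we fix $K\geq2$, distinct velocities $\ell_1,\dots,\ell_K$, scales $\lambda_j^\infty$, translations $y_j^\infty$ and signs $\iota_j=\pm1$, with all $\iota_j=1$ if $F(u)=u^2$. We set
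$$
W_j^\infty=\iota_jW_{\ell_j,\lambda_j^\infty,y_j^\infty},\qquad R^\infty=\sum_{j=1}^KW_j^\infty .
$$
By a \emph{multisoliton} we mean a solution of \eqref{NLW} on some interval $[T_0,\infty)$ such that
\begin{equation}\label{multi}
\|\vec u(t)-\vec R^\infty(t)\|_{\HH}\lesssim t^{-\sigma_0}\qquad\text{for some }\sigma_0>1 .
\end{equation}
Whatever its behaviour near the origin, such a solution extends to the region $\{t+|x|>T\}$ for $T$ large, by the small data theory and finite speed of propagation. The energy it radiates towards the past in this region is
$$
\Eo(T)=\liminf_{t\to-\infty}\int_{|x|>T+|t|}|\nabla_{t,x}u(t,x)|^2dx .
$$
If the collision were elastic, that is, if $u$ were global and converged to a sum of solitons as $t\to-\infty$ as well, then $\Eo(T)$ would vanish.

For radial solutions, in which all solitons are at rest at the origin, elastic collisions have been excluded in every dimension: see \cite{DKM13,DKM23} for $N$ odd, \cite{DKMM} for $N=4$, \cite{CDKM6} for $N=6$ and \cite{JL} for all $N\geq4$. For moving solitons the known results concern $N=5$. Martel and Merle constructed multisolitons in \cite{MM16}, see also \cite{Yuan}. In \cite{MM18} they obtained two-solitons with $\Eo(T)>0$, except when the two solitons have opposite signs and equal scales. Arbitrary parameters are considered in \cite{MM25}, where inelasticity holds under a non-cancellation assumption. These proofs of inelasticity end with the radial exterior energy estimate in five dimensions, whose analogue fails when $N$ is even \cite{CKS}. To our knowledge, neither the existence of multisolitons with distinct velocities nor their inelasticity was known for $N\geq6$.

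Our first result provides the solutions.

\begin{theorem}[Existence of multisolitons]\label{th:exist}
Let $N\geq6$. For every choice of the above parameters, there exists a solution of \eqref{NLW} satisfying \eqref{multi} with $\sigma_0=\frac N2-\frac54$.
\end{theorem}

Our main result applies to every multisoliton, and not only to those of Theorem \ref{th:exist}.

\begin{theorem}[Inelasticity]\label{th:main}
Let $N\geq6$. Assume that $K=2$, or that all the signs $\iota_j$ are equal. Then for any multisoliton $u$ there exists $c>0$ such that, for all large $T$,
\begin{equation}\label{lower}
\Eo(T)\geq c\,T^{-N-2}.
\end{equation}
In particular, $u$ does not converge to a sum of solitons as $t\to-\infty$.
\end{theorem}

\begin{remark}
The finite energy stationary solutions of $\pa_t^2u-\Delta u=u^2$ in $\R^6$ are nonnegative, so by \cite{CGS} the nonzero ones are translates and dilates of $W$. For this equation, which is the one studied in \cite{CDKM6}, Theorem \ref{th:main} therefore holds for any finite family of solitons with distinct velocities.
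\end{remark}

The leading term of the radiation is explicit. Write $\gamma_j=\gamma_{\ell_j}$ and $\Lambda W=x\cdot\nabla W+\frac{N-2}2W$. The tails of the solitons and their nonlinear interaction are
$$
U_j(t,x)=\iota_j\big(N(N-2)\lambda_j^\infty\big)^{\frac N2-1}|B_{\ell_j}(x-\ell_jt)|^{2-N},\qquad S_0=F\Big(\sum_jU_j\Big)-\sum_jF(U_j).
$$
For $\omega\in\mathbb S^{N-1}$ we define
\begin{equation}\label{defA}
\A(\omega)=\int_{\R^N}S_0(1+x\cdot\omega,x)\,dx+c_N\sum_{j}(\lambda_j^\infty)^2\gamma_j(1-\ell_j\cdot\omega)\sum_{k\neq j}U_k(\gamma_j,\gamma_j\ell_j),
\end{equation}
where $c_6=\frac23\|W\|_{L^2}^4\|\Lambda W\|_{L^2}^{-2}$ and $c_N=0$ for $N\geq7$. Theorem \ref{th:main} is the combination of the next two statements.

\begin{theorem}[Radiation of a multisoliton]\label{th:rad}
Let $N\geq6$, and let $K$ and the signs be arbitrary. If $\A\not\equiv0$, every multisoliton satisfies \eqref{lower}.
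\end{theorem}

\begin{proposition}[Absence of cancellation]\label{pr:nonzero}
If $K=2$, or if all the signs are equal, then $\A\not\equiv0$.
\end{proposition}

\begin{remark}
In five dimensions the radiation is produced by the slow variation of the scales \cite{MM18}. This effect is the second term of \eqref{defA}, and it is negligible for $N\geq7$. The first term has a different origin, the interaction of the tails at distances comparable to the time.
\end{remark}

\begin{remark}
We do not know whether $\A$ can vanish identically when $K\geq3$ and the signs are mixed. We also leave open the case of solutions converging to $R^\infty$ more slowly than in \eqref{multi}.
\end{remark}

The way we detect radiation has some resemblance to the work of Collot, Duyckaerts, Kenig and Merle \cite{CDKM} on channels of energy in even dimensions. The obstruction there is a resonance, polynomial in time, whose effect accumulates over dyadic scales. They circumvent it by estimating $\pa_tu$ outside all translated cones, and then averaging the equation in time over a window comparable to the radius. Their estimates are radial and we do not apply them directly. We test the equation against a free wave which is a high order time derivative and which lives on one dyadic family of null hyperplanes. For $N=6$, in the spirit of \cite{CDKM}, a second average over the same window, against the kernel of the linearised operator, determines the variation of the scales. No refined approximate solution is needed.

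Looking for the radiation in the tail $T\gg1$ is the strategy of \cite{MM18}. The construction follows the modulation and shooting scheme of \cite{CMM,CM,MM16}, and the energy functional, built on a multiplier depending on $x/t$, is a variant of those in \cite{MM16,MM25}. The description of radiation by plane waves is classical \cite{Fr}.

Section \ref{sec:not} collects notations and facts on solitons, and the averaged channel estimate is in Section \ref{sec:channel}. In Section \ref{sec:multi} we prove Theorem \ref{th:exist} and show that the decay \eqref{multi} improves automatically. Theorem \ref{th:rad} is proved in Section \ref{sec:rad} and Proposition \ref{pr:nonzero} in Section \ref{sec:sign}. The multiplier is constructed in Appendix \ref{app}.

\section{Notations and estimates for solitons}\label{sec:not}

We write $\Box=\pa_t^2-\Delta$, $\|\cdot\|_r$ for the norm of $L^r(\R^N)$, and $\|\cdot\|$ for that of $\HH$. We let $q=p+1=\frac{2N}{N-2}$ and $q'=\frac{2N}{N+2}$, so that $\dot H^1\subset L^q$ and $L^{q'}\subset\dot H^{-1}$. We fix $\ell_*$ with $\max_j|\ell_j|<\ell_*<1$, and
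$$
\sigma_*=\frac N2-\frac14,\qquad\delta=\frac12\min\Big(p-1,\frac18\Big).
$$
Since $1<p\leq2$, we have
\begin{equation}\label{F}
|F(a+b)-F(a)|\lesssim|a|^{p-1}|b|+|b|^p,\qquad|F'(a+b)-F'(a)|\lesssim|b|^{p-1}.
\end{equation}

We use the following standard facts on the Cauchy problem, see \cite{BCLPZ}, and \cite{DKM21} for solutions outside cones.
\begin{itemize}
\item[(a)] Data in $\HH$ generate a unique maximal solution $\vec u\in C(I,\HH)$ with locally finite Strichartz norms. It depends continuously on the data, and satisfies finite speed of propagation and the local conservation laws of energy and momentum.
\item[(b)] For each $L$ there is $\eta_L>0$ with the following property. If $\mathcal K$ is a compact subset of the ball of radius $L$ in $\HH$, data within distance $\eta_L$ of $\mathcal K$ generate solutions on a common time interval, with uniformly bounded Strichartz norms.
\item[(c)] Small data generate global solutions, and $\sup_t\|\vec u(t)-\vec u_F(t)\|\lesssim\|\vec u(0)\|^p$, where $u_F$ is the free wave with the same data.
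\end{itemize}

For $(\lambda_j,y_j)$ in a fixed small neighbourhood of $(\lambda_j^\infty,y_j^\infty)$, we let
$$
W_j=\iota_jW_{\ell_j,\lambda_j,y_j},\qquad R=\sum_jW_j,\qquad S=F(R)-\sum_jF(W_j),\qquad d(t,x)=\min_j|x-\ell_jt|.
$$
Then
\begin{equation}\label{I}
|S|+\sum_j|F'(R)-F'(W_j)|\,|W_j|\lesssim\mathcal I:=\langle d\rangle^{-4}\langle|t|+d\rangle^{2-N}.
\end{equation}
Indeed, if $m_1\geq m_2$ are the two largest of the numbers $|W_j(t,x)|$, the left-hand side is $O(m_1^{p-1}m_2)$. Moreover $m_1\lesssim\langle d\rangle^{2-N}$, and $m_2\lesssim\langle|t|+d\rangle^{2-N}$ because the velocities are distinct. Integrating, we obtain for $t\geq2$
\begin{equation}\label{Inorm}
\|\mathcal I(t)\|_2\lesssim t^{-\frac N2-1},\qquad\|\mathcal I(t)\|_{q'}\lesssim t^{-\frac N2-1}\log t .
\end{equation}

We next consider a single soliton. The operator $-\Delta-pW^{p-1}$ has exactly one negative direction in $\dot H^1$, and its kernel is spanned by $\Lambda W,\pa_1W,\dots,\pa_NW$ \cite{Rey,DM}. Let $-\mu^2$ be its negative eigenvalue and $Y$ the eigenfunction. Then $Y$ and its derivatives are $O(e^{-\mu'|x|})$ for all $\mu'<\mu$. Given $|\ell|<1$, set
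$$
Q=W(B_\ell\,\cdot),\qquad e=\mu/\gamma_\ell,\qquad Y^\pm(x)=\exp(\mp\mu\gamma_\ell\,\ell\cdot x)\,Y(B_\ell x).
$$
The functions $Y^\pm$ decay exponentially. By Lorentz invariance, $\exp(\pm et)Y^\pm(x-\ell t)$ solves the equation linearised at $Q(x-\ell t)$. Let $\vec Y^\pm=(Y^\pm,\dot Y^\pm)$ with $\dot Y^\pm=\pm eY^\pm-\ell\cdot\nabla Y^\pm$. For $\vec g=(g,\dot g)\in\HH$, define
$$
a^\pm(\vec g)=\int\dot g\,Y^\mp-g\,\dot Y^\mp,\qquad\mathsf H(\vec g)=\int|\nabla g|^2+\dot g^2+2\dot g\,\ell\cdot\nabla g-pQ^{p-1}g^2 .
$$
Let $\mathcal V$ be the span of the functions $(\Lambda W)(B_\ell\,\cdot),\pa_1Q,\dots,\pa_NQ$. We fix $Z_0,\dots,Z_N\in C_c^\infty$ such that the linear forms $g\mapsto\int gZ_k$ form a basis of the dual of $\mathcal V$.

\begin{lemma}[Coercivity]\label{lem:coer}
The forms $a^\pm$ vanish on $(g,-\ell\cdot\nabla g)$ for $g\in\mathcal V$. There exist $c,C>0$ such that for all $\vec g\in\HH$,
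$$
\mathsf H(\vec g)\geq c\|\vec g\|^2-C\Big(a^+(\vec g)^2+a^-(\vec g)^2+\sum_k\Big(\int gZ_k\Big)^2\Big).
$$
\end{lemma}

\begin{proof}
We have
$$
\mathsf H(\vec g)=\int\big(|\nabla g|^2-(\ell\cdot\nabla g)^2-pQ^{p-1}g^2\big)+\int(\dot g+\ell\cdot\nabla g)^2 .
$$
Changing variables by $B_\ell$, we see that $\mathsf H$ has one negative direction, and that its kernel is $\{(g,-\ell\cdot\nabla g):g\in\mathcal V\}$. For the associated bilinear form, the linearised equation gives $\mathsf H(\vec Y^\pm,\vec g)=\pm e\,a^\mp(\vec g)$. This proves the first claim, and shows that $\mathsf H(\vec Y^\pm)=0$.

It also shows that the plane spanned by $\vec Y^\pm$ meets the kernel trivially. A form with one negative direction cannot vanish on such a plane, so $\mathsf H$ has signature $(1,1)$ on it. Hence $\mathsf H\geq0$ on its orthogonal complement $\{a^+=a^-=0\}$, with equality only on the kernel. As $\mathsf H$ is a compact perturbation of a positive definite form, the inequality follows.
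\end{proof}

\section{Channels of energy for time averages}\label{sec:channel}

Fix $g_0\in C_c^\infty((1,2))$, nonnegative and nonzero, and let $g=g_0^{(N+2)}$. Integrating by parts, we find that
\begin{equation}\label{cg}
c_g:=\int g(s)s^{-2}ds>0 .
\end{equation}
Given $b\in C^\infty(\mathbb S^{N-1})$, we define the free waves
$$
\phi(t,x)=\int_{\mathbb S^{N-1}}g(t-x\cdot\omega)b(\omega)\,d\omega,\qquad\phi_T(t,x)=\phi\Big(\frac tT,\frac xT\Big).
$$
In all dimensions, $\phi_T(t)$ is supported in $\{|x|\geq\rho_T(t)\}$, where $\rho_T(t)=\max(T-t,\,t-2T,\,0)$. Furthermore,
\begin{equation}\label{phi}
|\phi|+|\nabla_{t,x}\phi|\lesssim\langle x\rangle^{-\frac{N-1}2}\big\langle|x|-|t|\big\rangle^{-2},\qquad\|\vec\phi_T(t)\|_{L^2\times\dot H^{-1}}=CT^{\frac N2}.
\end{equation}
To see this, note that $\hat g$ is a Schwartz function vanishing to order $N+2$ at $0$. The spatial Fourier transform of $\phi$ is $O(|\xi|^{1-N}|\hat g(|\xi|)|)$, so the conserved norm in \eqref{phi} is finite, and its value follows by scaling. By stationary phase in $\omega$ and two integrations by parts in the frequency, the part of $\phi$ at dyadic frequency $\nu$ is bounded by
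$$
C\nu\min(\nu^{N+2},\nu^{-3})\,(1+\nu|x|)^{-\frac{N-1}2}\big(1+\nu\big||x|-|t|\big|\big)^{-2}.
$$
Summing over $\nu$ gives the pointwise bound, and derivatives are treated alike.

\begin{proposition}[Averaged channel estimate]\label{pr:channel}
Let $\Box v=f$ in $\{t+|x|>T\}$, where, locally in time, $\vec v$ and $f$ are restrictions of continuous functions with values in $\HH$ and $L^{q'}$. Assume that $f\phi_T$ is integrable and that $\|\vec v(t)\|\to0$ as $t\to+\infty$. Then
$$
\Big|\iint f\phi_T\Big|\lesssim T^{\frac N2}\liminf_{t\to-\infty}\|\nabla_{t,x}v(t)\|_{L^2(|x|>T+|t|)}.
$$
\end{proposition}

\begin{proof}
The function $J(t)=\int\phi_T\,\pa_tv-v\,\pa_t\phi_T$ satisfies $J'=\int f\phi_T$, and tends to $0$ at $+\infty$ by \eqref{phi}. For $t<0$ it involves only the values of $\vec v(t)$ in $\{|x|>T+|t|\}$. These extend to $\R^N$ with a comparable norm in $\HH$, the constant being independent of the radius by scaling. Thus $|J(t)|\lesssim T^{N/2}\|\nabla_{t,x}v(t)\|_{L^2(|x|>T+|t|)}$, and we let $t\to-\infty$.
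\end{proof}

The next lemma will control the nonlinearity far from the solitons.

\begin{lemma}\label{lem:far}
Let $I\subset\R$, and let $n(f)=\sup_{t\in I}\|\nabla f(t)\|_{L^2(|x|>\rho_T(t))}$ for functions $f$ such that $f(t)$ is the restriction of an element of $\dot H^1$. Then
$$
\int_I\int|f_1|^{p-1}|f_2|\,|\phi_T|\,dx\,dt\lesssim T^{\frac N2}\,n(f_1)^{p-1}\,n(f_2).
$$
\end{lemma}

\begin{proof}
Integrating along rays, we have $\int_{|x|=r}f^2\lesssim r\int_{|x|>r}|\nabla f|^2$. By H\"older's inequality on the sphere, for $r>\rho_T(t)$,
$$
\int_{|x|=r}|f_1|^{p-1}|f_2|\lesssim r^{(N-1)(1-\frac p2)+\frac p2}\,n(f_1)^{p-1}n(f_2)=r^{\frac N2-2}\,n(f_1)^{p-1}n(f_2).
$$
By \eqref{phi}, $\int_0^\infty r^{\frac N2-2}\sup_{|x|=r}|\phi_T|\,dr\lesssim T^{\frac N2-1}\langle t/T\rangle^{-3/2}$. We conclude by integrating in time.
\end{proof}

\section{Estimates close to a multisoliton}\label{sec:multi}

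In this section we prove Theorem \ref{th:exist} and the following result.

\begin{proposition}[Improved decay]\label{pr:decay}
If $u$ is a multisoliton, there exist $C^1$ parameters $\lambda_j(t)$, $y_j(t)$ such that, for large $t$, the function $\eps=u-R$ satisfies
\begin{equation}\label{decay}
\Big\|\Big(\eps,\ \pa_tu+\sum_j\ell_j\cdot\nabla W_j\Big)\Big\|\lesssim t^{-\sigma_*},\qquad|\lambda_j-\lambda_j^\infty|+|y_j-y_j^\infty|\lesssim t^{1-\sigma_*}.
\end{equation}
\end{proposition}

\subsection{Modulation}
We denote by $Z_{j,k}$, $a_j^\pm$ and $\mathsf H_j$ the objects of Lemma \ref{lem:coer} for $\ell=\ell_j$, rescaled by $\lambda_j$ and centred at $\ell_jt+y_j$, and we let $e_j=\mu/\gamma_j$. Suppose that $\|\vec u(t)-\vec R^\infty(t)\|$ is small on an interval of large times. The implicit function theorem gives unique $C^1$ parameters such that
\begin{equation}\label{ortho}
\vec\eps=(\eps,\dot\eps)=\Big(u-R,\ \pa_tu+\sum_j\ell_j\cdot\nabla W_j\Big)\quad\text{satisfies}\quad\int\eps Z_{j,k}=0\ \text{ for all }j,k,
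\end{equation}
and $\|\vec\eps\|+|\lambda_j-\lambda_j^\infty|+|y_j-y_j^\infty|\lesssim\|\vec u-\vec R^\infty\|$. Set
$$
M_j=\lambda_j'\pa_\lambda W_j+y_j'\cdot\pa_yW_j,\qquad\NN=F(R+\eps)-F(R),\qquad\widetilde\NN=\NN-F'(R)\eps,
$$
so that $|\widetilde\NN|\lesssim|\eps|^p$ by \eqref{F}. The equation becomes
\begin{equation}\label{system}
\pa_t\eps=\dot\eps-\sum_jM_j,\qquad\pa_t\dot\eps=\Delta\eps+\NN+S+\sum_j\ell_j\cdot\nabla M_j,
\end{equation}
and differentiating the equation of the soliton with respect to its parameters gives
\begin{equation}\label{kernel}
\Delta M_j=(\ell_j\cdot\nabla)^2M_j-F'(W_j)M_j .
\end{equation}
Differentiating \eqref{ortho} in time, we obtain
\begin{equation}\label{mod}
|\lambda_j'|+|y_j'|\lesssim\|\vec\eps\|,\qquad|M_j|+\langle x-\ell_jt\rangle|\nabla M_j|\lesssim\|\vec\eps\|\,|W_j| .
\end{equation}
We write $a_j^\pm=a_j^\pm(\vec\eps)$ and $a^\pm=(a_1^\pm,\dots,a_K^\pm)$. Then
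\begin{equation}\label{ode}
\Big|\frac d{dt}a_j^\pm\mp\frac{e_j}{\lambda_j}a_j^\pm\Big|\lesssim\|\vec\eps\|^p+t^{-2}\|\vec\eps\|+t^{-\frac N2-1}.
\end{equation}
Indeed, the equation linearised at $W_j$ gives the left-hand side, and $M_j$ does not contribute by Lemma \ref{lem:coer}. The term $\widetilde\NN$ and the variation of the parameters in $Y^\pm$ give $O(\|\vec\eps\|^p)$. The terms $(F'(R)-F'(W_j))\eps$ and $M_k$, $k\neq j$, give $O(t^{-2}\|\vec\eps\|)$ because $Y^\pm$ decays exponentially. Finally $S$ is bounded by \eqref{Inorm}. In particular, if $\|\vec\eps\|\lesssim t^{-\sigma}$ with $1<\sigma\leq\sigma_*$, the right-hand side of \eqref{ode} is $O(t^{-\sigma-2\delta})$.

\subsection{The energy estimate}
The following multiplier is constructed in Appendix \ref{app}.

\begin{lemma}\label{lem:chi}
For every $\eta>0$ there exist $r_0>0$, a smooth map $\chi:\R^N\to\R^N$ and $\kappa\in C_c^\infty(\R^N)$ with the following properties. One has $|\chi|\leq\ell_*$. With $D=D\chi(z)$, both $D$ and $Dz$ are bounded. On the disjoint balls $B(\ell_j,r_0)$, $\chi=\ell_j$ and $\kappa=0$. Finally, for all $z,w\in\R^N$ and $v\in\R$,
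$$
\mathfrak q:=w\cdot D(w+zv)+\Big(\frac12\tr D-\kappa\Big)(v^2-|w|^2)\leq(2+\eta)\,h,\qquad h:=\frac{v^2+|w|^2}2+v\,\chi\cdot w .
$$
\end{lemma}

\begin{lemma}[Gain of decay]\label{lem:gain}
Let $1<\sigma\leq\sigma_*$ and $B\geq1$. There exist $T_*,C>0$ such that the following holds whenever $T_*\leq T<T_1\leq\infty$. Assume that $u$ has the decomposition \eqref{ortho} for $T\leq t\leq T_1$, with
$$
\|\vec\eps(t)\|\leq Bt^{-\sigma},\qquad|a^\pm(t)|\leq Bt^{-\sigma-\delta}.
$$
If $T_1<\infty$, assume also that $\|\vec\eps(T_1)\|+\|\vec\eps(T_1)\|_{L^2\times\dot H^{-1}}\leq BT_1^{-\sigma-\delta}$. Then $\|\vec\eps(t)\|\leq Ct^{-\sigma-\delta/2}$ on the same interval.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{Low frequencies.} We claim that
\begin{equation}\label{L2}
\|\eps(t)\|_2\lesssim t^{1-\sigma-\delta}.
\end{equation}
Fix $t$, and let $P$ be a smooth projection on frequencies smaller than $\nu=t^{-1/2}$. We have $\|(1-P)\eps(t)\|_2\lesssim t^{\frac12-\sigma}$. For $P\eps$ we apply Duhamel's formula for the free flow to \eqref{system}, starting from $T_1$. When $T_1=\infty$ there is no boundary term, since $\vec\eps\to0$ in $\HH$. This gives
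$$
\|P\eps(t)\|_2\lesssim t^{-\sigma}+\int_t^{T_1}\Big(\sum_j\|PM_j\|_2+\|P\NN\|_{\dot H^{-1}}+\|S\|_{q'}\Big)dt'.
$$
By \eqref{mod} and Bernstein's inequality from $L^{2N/(N+1)}$, $\|PM_j\|_2\lesssim\nu^{1/2}\|\vec\eps\|$. By \eqref{F}, $\NN$ is the sum of a term bounded by $C|\eps|^p\in L^{q'}$ and of a term bounded by $C|R|^{p-1}|\eps|$. The latter has norm $O(\|\vec\eps\|)$ in $L^{2N/(N+4)}$, because $|R|^{p-1}$ is bounded in $L^{N/3}$. Hence $\|P\NN\|_{\dot H^{-1}}\lesssim\|\vec\eps\|^p+\nu\|\vec\eps\|$. Together with \eqref{Inorm} and $\sigma>1$, this proves \eqref{L2}.

\medskip\noindent\textbf{Step 2.} \emph{The functional.} Choose $\eta\in(0,1)$ such that $c_1:=\frac{2+\e\eta}{1-\eta}$, with the factor $\e$ equal to $1$, is smaller than $2\sigma$; that is, $c_1=(2+\eta)/(1-\eta)<2\sigma$. We use Lemma \ref{lem:chi} with $z=x/t$ and $(v,w)=(\dot\eps,\nabla\eps)$. Let $G$ be the primitive of $F$ vanishing at $0$, and
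$$
\G=G(R+\eps)-G(R)-F(R)\eps,\qquad\E=\int h-\G+\frac\kappa t\,\eps\dot\eps .
$$
By Hardy's inequality, $|\E|\lesssim\|\vec\eps\|^2$.

Let $\varphi_j$ be a cut-off with values in $[0,1]$, equal to $1$ for $|x-\ell_jt|\leq\sqrt t$ and to $0$ for $|x-\ell_jt|\geq r_0t$, such that $|\nabla\varphi_j|\lesssim(|x-\ell_jt|\log t)^{-1}$. Let $J=\int(1-\sum_j\varphi_j^2)h$. Since $p\leq2$, we have $\G\leq\frac12\sum_jF'(W_j)\eps^2+C|\eps|^{p+1}$. Moreover $\chi=\ell_j$ on the support of $\varphi_j$. Hardy's inequality and \eqref{L2} thus give
$$
\E\geq J+\frac12\sum_j\mathsf H_j(\varphi_j\vec\eps)-\frac C{\log t}\|\vec\eps\|^2-Ct^{-2\sigma-\delta}.
$$
The pair $\varphi_j\vec\eps$ satisfies the orthogonality conditions for $Z_{j,k}$, and $a_j^\pm(\varphi_j\vec\eps)=O(t^{-\sigma-\delta})$. As $h\geq\frac{1-\ell_*}2(\dot\eps^2+|\nabla\eps|^2)$, we also have $\|\vec\eps\|^2\lesssim J+\sum_j\|\varphi_j\vec\eps\|^2$. By Lemma \ref{lem:coer}, for large $t$,
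\begin{equation}\label{coer}
\E\geq(1-\eta)J+c\|\vec\eps\|^2-Ct^{-2\sigma-\delta}.
\end{equation}

\medskip\noindent\textbf{Step 3.} \emph{Time derivative.} Using \eqref{system}, \eqref{kernel} and $\nabla_{t,x}\G=\NN\nabla_{t,x}\eps+\widetilde\NN\nabla_{t,x}R$, we find after integrating by parts
\begin{align*}
\frac d{dt}\int(h-\G)={}&-\frac1t\int\Big[\nabla\eps\cdot D(\nabla\eps+z\dot\eps)+\frac12\tr D\,(\dot\eps^2-|\nabla\eps|^2)\Big]-\frac1t\int\G\tr D\\
&+\int S(\dot\eps+\chi\cdot\nabla\eps)+\sum_j\int\big(F'(R)-F'(W_j)\big)M_j\,\eps\\
&+\sum_j\int(\chi-\ell_j)\cdot\Big[(\ell_j\cdot\nabla M_j)\nabla\eps-\dot\eps\nabla M_j-\widetilde\NN\nabla W_j\Big],\\
\frac d{dt}\int\frac\kappa t\eps\dot\eps={}&\int\frac\kappa t\Big[\dot\eps^2-|\nabla\eps|^2+\eps(\NN+S)+\sum_j\big(\eps\,\ell_j\cdot\nabla M_j-\dot\eps M_j\big)\Big]\\
&+O\big(t^{-2}\|\eps\|_2\|\vec\eps\|\big).
\end{align*}
These identities hold for solutions in $\HH$. Indeed, $\int(h-\G)$ is the weighted energy and momentum of $u$, to which (a) applies, plus terms that are affine in $\vec u$ with smooth decaying coefficients.

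We now bound the error terms.
\begin{itemize}
\item By \eqref{Inorm}, the terms containing $S$ are $O(t^{-\sigma-\frac54}\|\vec\eps\|)$.
\item By \eqref{I} and \eqref{mod}, the term containing $F'(R)-F'(W_j)$ is $O(\|\mathcal I\|_{q'}\|\vec\eps\|^2)=O(t^{-2}\|\vec\eps\|^2)$.
\item Both $\chi-\ell_j$ and $\kappa$ vanish for $|x-\ell_jt|\leq r_0t$. In the complement, $\nabla M_j$ and $t^{-1}M_j$ have $L^2$ norm $O(t^{1-\frac N2}\|\vec\eps\|)$, so the remaining terms containing $M_j$ are $O(t^{-2}\|\vec\eps\|^2)$.
\item In the same region $\nabla W_j$ has $L^q$ norm $O(t^{-N/2})$. The term containing $\widetilde\NN$ is therefore $O(t^{-\frac N2-p\sigma})=O(t^{-2\sigma-2})$, because $\frac N2-(2-p)\sigma\geq\frac N2(p-1)>2$.
\item Where $\tr D$ or $\kappa$ is nonzero, $|R|^{p-1}\lesssim t^{-2}d^{-2}$. The terms containing $\G$ and $\eps\NN$ are thus $O(t^{-3}\|\vec\eps\|^2+t^{-1}\|\vec\eps\|^{p+1})$.
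\end{itemize}
With \eqref{L2}, we arrive at
$$
\E'=-\frac1t\int\mathfrak q+O(t^{-2\sigma-1-\delta}).
$$

\medskip\noindent\textbf{Step 4.} \emph{Conclusion.} Since $\mathfrak q=0$ on the supports of the $\varphi_j$, Lemma \ref{lem:chi} gives $\int\mathfrak q\leq(2+\eta)J$. By \eqref{coer},
$$
(t^{c_1}\E)'\geq-Ct^{c_1-2\sigma-1-\delta}.
$$
We integrate from $t$ to $T_1$. The boundary term vanishes if $T_1=\infty$, as $c_1<2\sigma$, and it is $O(T_1^{c_1-2\sigma-2\delta})$ otherwise. Hence $\E(t)\lesssim t^{-2\sigma-\delta}$, and \eqref{coer} ends the proof.
\end{proof}

\subsection{Decay and existence of multisolitons}

\begin{proof}[Proof of Proposition \ref{pr:decay}]
By \eqref{multi}, $\|\vec\eps\|\lesssim t^{-\sigma}$ for some $\sigma\in(1,\sigma_*]$. We integrate \eqref{ode} from infinity for $a_j^+$ and from a fixed time for $a_j^-$, and get $|a^\pm|\lesssim t^{-\sigma-2\delta}$. Lemma \ref{lem:gain} with $T_1=\infty$ then replaces $\sigma$ by $\sigma+\delta/2$. After finitely many steps we reach $\sigma_*$. The bound on the parameters follows by integrating \eqref{mod}.
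\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}]
Let $\sigma=\sigma_*$, let $T_0$ be large and let $T_1>T_0$.

\medskip\noindent\textbf{Step 1.} \emph{Uniform estimates.} For each soliton, the forms $a_j^\pm$ and $\int\eps Z_{j,k}$ are linearly independent, so they have a dual family in $C_c^\infty\times C_c^\infty$. The interactions between different solitons are exponentially small in $T_1$. For $\xi$ in the closed unit ball of $\R^K$, we may therefore choose a linear combination $\vec\eps(T_1)$ of these functions, depending linearly on $\xi$, which satisfies \eqref{ortho} with the parameters $(\lambda_j^\infty,y_j^\infty)$, and
$$
a^+(T_1)=0,\qquad a^-(T_1)=T_1^{-\sigma-\delta}\xi .
$$
Its norms in $\HH$ and in $L^2\times\dot H^{-1}$ are $O(T_1^{-\sigma-\delta})$. We solve \eqref{NLW} backwards from $\vec R^\infty(T_1)+\vec\eps(T_1)$. Let $T(\xi)\geq T_0$ be the smallest time such that, on $[T(\xi),T_1]$, the solution exists and satisfies
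$$
\|\vec\eps\|\leq t^{-\sigma},\qquad|a^\pm|\leq t^{-\sigma-\delta},\qquad|\lambda_j-\lambda_j^\infty|+|y_j-y_j^\infty|\leq t^{-1}.
$$
By (b), the solution does not blow up as long as these bounds hold. Lemma \ref{lem:gain} improves the first bound. Integrating \eqref{mod} from $T_1$ improves the third one to $Ct^{1-\sigma}$, and integrating \eqref{ode} from $T_1$ gives $|a^+|\lesssim t^{-\sigma-2\delta}$.

Suppose that $T(\xi)>T_0$ for all $\xi$. Then $m(t)=t^{2\sigma+2\delta}|a^-(t)|^2$ equals $1$ at $t=T(\xi)$. By \eqref{ode}, $m'<0$ whenever $m=1$. Hence $T(\xi)$ is continuous, and equals $T_1$ when $|\xi|=1$. The map $\xi\mapsto T(\xi)^{\sigma+\delta}a^-(T(\xi))$ is then a retraction of the ball onto its boundary, which is impossible. Thus $T(\xi)=T_0$ for some $\xi$.

\medskip\noindent\textbf{Step 2.} \emph{Passage to the limit.} Taking $T_1=n$, we obtain solutions $u_n$ on $[T_0,n]$ with
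$$
\|\vec u_n(t)-\vec R^\infty(t)\|\leq Ct^{1-\sigma},
$$
where $C$ is independent of $n$ and $T_0$. By (b), their Strichartz norms on compact intervals are uniformly bounded. By Rellich's and Ascoli's theorems, a subsequence converges in $L^2_{\mathrm{loc}}$ in space-time, and weakly in $\HH$ at each time. The limit $u$ solves \eqref{NLW} in the sense of distributions and has locally finite Strichartz norms, so it is a solution in the sense of (a). It satisfies the same bound, and $\sigma-1=\frac N2-\frac54>1$.
\end{proof}

\section{Radiation of a multisoliton}\label{sec:rad}

Let $u$ be a multisoliton and $\sigma=\sigma_*$. We use the parameters of Proposition \ref{pr:decay}, and we write
$$
v=u-R^\infty,\qquad f=\Box v=F(u)-\sum_jF(W_j^\infty).
$$
Theorem \ref{th:rad} is a consequence of the following asymptotics.

\begin{proposition}\label{pr:asymp}
For $T$ large, $f\phi_T$ is integrable, and
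$$
\lim_{T\to\infty}T\iint f\phi_T=c_g\int_{\mathbb S^{N-1}}\A(\omega)b(\omega)\,d\omega .
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:rad}]
The function $S_0$ is homogeneous of degree $-N-2$ and is $O(d^{-4})$ on the unit sphere of $\R^{1+N}$, hence integrable there. In polar coordinates,
\begin{equation}\label{polar}
\int_{\R^N}S_0(1+x\cdot\omega,x)\,dx=\int_{\mathbb S^N}(t-x\cdot\omega)_+\,S_0(t,x),
\end{equation}
so $\A$ is continuous. If $\A\not\equiv0$, we can choose $b$ with $\int\A b\neq0$. The energy of $R^\infty$ in $\{|x|>T+|t|\}$ tends to $0$ as $t\to-\infty$. Propositions \ref{pr:channel} and \ref{pr:asymp} therefore give $T^{-1}\lesssim T^{N/2}\sqrt{\Eo(T)}$ for large $T$.
\end{proof}

It remains to prove Proposition \ref{pr:asymp}. When $N=6$, the bound \eqref{decay} on the scales is not precise enough, and we first compute their time averages. Let
$$
\mu_j(\lambda)=\int F(\iota_jW_{\ell_j,\lambda,y})\,dx=\frac{\iota_j\lambda^{\frac N2-1}}{\gamma_j}\int W^p,\qquad\Phi_j=\sum_{k\neq j}U_k(1,\ell_j).
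$$

\subsection{Time averages of the scales in six dimensions}

\begin{lemma}\label{lem:scale}
Let $N=6$ and $\psi\in C_c^\infty((0,\infty))$. Then
$$
\lim_{T\to\infty}T\int\psi''\Big(\frac tT\Big)\big(\lambda_j(t)-\lambda_j^\infty\big)dt=\frac{\mu_j'(\lambda_j^\infty)\,\Phi_j}{\gamma_j\|\Lambda W\|_2^2}\int\psi(t)t^{-4}dt .
$$
\end{lemma}

\begin{proof}
Here $\sigma=\frac{11}4$ and $F'$ is Lipschitz. Let $r=\langle x-\ell_jt\rangle$, $V=F'(W_j^\infty)$, $w_k=W_k-W_k^\infty$ and $\Theta=\pa_\lambda W_j^\infty$. Then
$$
(\Box-V)\Theta=0,\quad|\Theta|\lesssim r^{-4},\quad\|\Theta\|_2^2=\frac{\|\Lambda W\|_2^2}{\gamma_j},\quad\int V\Theta=\mu_j'(\lambda_j^\infty),
$$
and $|w_k|\lesssim t^{-7/4}\langle x-\ell_kt\rangle^{-4}$ by \eqref{decay}. We test the equation of $v$ against $\Psi\Theta$, where
$$
\Psi=\psi\Big(\frac\tau T\Big)\,\zeta\Big(\frac{x-\ell_jt}T\Big),\qquad\tau=\gamma_j^2(t-\ell_j\cdot x),
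$$
and $\zeta$ is a cut-off equal to $1$ near $0$. We take the support of $\zeta$ so small that, on the support of $\Psi$, $t\approx T$ and the other solitons are at distance $\gtrsim T$. Since $\tau=t$ for $x=\ell_jt$, we have $|\Psi-\psi(t/T)|\lesssim r/T$. The tested equation reads
\begin{equation}\label{tested}
\iint v\,(\Box-V)(\Psi\Theta)=\iint(f-Vv)\Psi\Theta .
\end{equation}
We evaluate the two space integrals at a fixed time $t\approx T$, up to $o(T^{-4})$.

\medskip\noindent\textbf{Step 1.} \emph{The left-hand side.} We have $\pa_t\tau\,\pa_t\Theta=\nabla\tau\cdot\nabla\Theta$ and $(\pa_t\tau)^2-|\nabla\tau|^2=\gamma_j^2$. Therefore $(\Box-V)(\Psi\Theta)$ is supported in $\{r\lesssim T\}$, is $O(T^{-2}r^{-4})$, and
$$
(\Box-V)(\Psi\Theta)=\gamma_j^2T^{-2}\psi''(t/T)\Theta+O(T^{-3}r^{-3}).
$$
We write $v=\eps+\sum_kw_k$. On the support of $\Psi$, the functions $\eps$ and $w_k$, $k\neq j$, have $L^3$ norm $O(T^{-11/4})$. As $\|r^{-4}\|_{L^{3/2}(r\lesssim T)}\lesssim\log T$, they contribute $O(T^{-19/4}\log T)$. Next,
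$$
w_j=(\lambda_j-\lambda_j^\infty)\Theta+(y_j-y_j^\infty)\cdot\pa_yW_j^\infty+O(T^{-7/2}r^{-4}),
$$
and $\int\Theta\,\pa_yW_j^\infty=0$ by parity. Hence
$$
\int v\,(\Box-V)(\Psi\Theta)\,dx=\gamma_j\|\Lambda W\|_2^2\,T^{-2}\psi''(t/T)(\lambda_j-\lambda_j^\infty)+o(T^{-4}).
$$

\medskip\noindent\textbf{Step 2.} \emph{The right-hand side.} We decompose $f-Vv=f_1+f_2+f_3+S$, with
\begin{gather*}
f_1=F(u)-F(R)-V\eps,\qquad f_2=F(W_j)-F(W_j^\infty)-Vw_j,\\
f_3=\sum_{k\neq j}\big(F(W_k)-F(W_k^\infty)-Vw_k\big).
\end{gather*}
On the support of $\Psi$ we have
$$
|f_1|\lesssim\eps^2+|\eps|(T^{-7/4}r^{-4}+T^{-4}),\qquad|f_3|\lesssim T^{-23/4}r^{-4},
$$
so these two terms contribute $O(T^{-9/2})$. At fixed time, $f_2=((\ell_j\cdot\nabla)^2-\Delta-V)w_j$, and thus $\int f_2\Theta=0$. Since $|f_2|\lesssim T^{-7/2}r^{-8}$, it follows that $\int f_2\Psi\Theta=O(T^{-9/2})$. Finally, on the support of $\Psi$,
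$$
S=F'(W_j)\sum_{k\neq j}W_k+O(T^{-8}),\qquad\sum_{k\neq j}W_k=t^{-4}\Phi_j+o(T^{-4})+O(rT^{-5}).
$$
We obtain
$$
\int(f-Vv)\Psi\Theta\,dx=\mu_j'(\lambda_j^\infty)\,\Phi_j\,\psi(t/T)\,t^{-4}+o(T^{-4}).
$$
Integrating in time and using \eqref{tested} gives the lemma.
\end{proof}

\subsection{The leading term of the radiation}

\begin{proof}[Proof of Proposition \ref{pr:asymp}]
For $t<T/2$ we set $(\lambda_j,y_j)=(\lambda_j^\infty,y_j^\infty)$, so that $R=R^\infty$ there. We split
$$
f=\big(F(u)-F(R)\big)+S+\sum_j\big(F(W_j)-F(W_j^\infty)\big).
$$

\medskip\noindent\textbf{Step 1.} \emph{The remainder.} We show that
\begin{equation}\label{rem}
\iint|F(u)-F(R)|\,|\phi_T|=o(T^{-1}).
\end{equation}
Let $C_1=2/(1-\ell_*)$. For $T/2\leq t\leq C_1T$, \eqref{phi} gives $\|\phi_T\|_q\lesssim T^{\frac N2-1}$ and $\||R|^{p-1}\phi_T\|_{q'}\lesssim T^{\frac N2-3}\log T$. By \eqref{F} and \eqref{decay}, these times contribute
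$$
O\big(T^{\frac N2-2-\sigma}\log T+T^{\frac N2-p\sigma}\big)=o(T^{-1}).
$$
For the other times we use Lemma \ref{lem:far}, and we claim that
\begin{equation}\label{ext}
n(R)\lesssim T^{1-\frac N2},\qquad n(u-R)\lesssim T^{-\sigma}.
\end{equation}
For $t\geq C_1T$ we have $\rho_T(t)\geq\ell_*t$, and \eqref{ext} follows from \eqref{decay}.

For $t<T/2$, the region $\{|x|>T-t\}$ is the backward domain of dependence of $\{|x|>T/2\}$ at time $T/2$. At that time we multiply $\vec u$ and the $\vec W_j^\infty$ by a cut-off at scale $T$, equal to $1$ for $|x|\geq T/2$ and to $0$ for $|x|\leq\ell_*T/2$. The truncated data have norm $O(T^{1-N/2})$. By \eqref{decay}, the truncation of $\vec u-\vec R^\infty$ has norm $O(T^{-\sigma})$. We apply (c) and finite speed of propagation to each of the solutions $u,W_1^\infty,\dots,W_K^\infty$. In the region considered, each of them differs from the corresponding free wave by $O(T^{(1-\frac N2)p})=O(T^{-\frac N2-1})$ in energy. This proves \eqref{ext}.

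By \eqref{F}, \eqref{ext} and Lemma \ref{lem:far}, the times outside $[T/2,C_1T]$ contribute $O(T^{\frac N2-2-\sigma})=O(T^{-7/4})$. Thus \eqref{rem} holds.

\medskip\noindent\textbf{Step 2.} \emph{The interaction of the tails.} As $T\to\infty$, $T^{N+2}S(Tt,Tx)\to S_0(t,x)$ almost everywhere. By \eqref{I}, these functions are dominated by $Cd^{-4}(|t|+d)^{2-N}$. This is integrable on the support of $\phi$, where $|t|+|x|\geq1$, and where $d\gtrsim|t|+|x|$ outside a bounded set. By dominated convergence and homogeneity,
$$
T\iint S\phi_T\longrightarrow\iint S_0\phi=c_g\int b(\omega)\int_{\R^N}S_0(1+x\cdot\omega,x)\,dx\,d\omega .
$$

\medskip\noindent\textbf{Step 3.} \emph{The variation of the parameters.} For $t\geq T/2$ we have
$$
|F(W_j)-F(W_j^\infty)|\lesssim t^{1-\sigma}\langle x-\ell_jt\rangle^{-N-2},\qquad|\nabla\phi_T|\lesssim T^{-1}.
$$
Since $\sigma>2$,
$$
\iint\big(F(W_j)-F(W_j^\infty)\big)\phi_T=\int\big(\mu_j(\lambda_j(t))-\mu_j(\lambda_j^\infty)\big)\phi_T(t,\ell_jt)\,dt+o(T^{-1}).
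$$
The last integral is over $t\approx T$, so it is $O(T^{2-\sigma})$. This is $o(T^{-1})$ if $N\geq7$, and the proof is complete in that case.

Let $N=6$. Then $\mu_j(\lambda_j)-\mu_j(\lambda_j^\infty)=\mu_j'(\lambda_j^\infty)(\lambda_j-\lambda_j^\infty)+O(T^{-7/2})$. Since $g$ is a second derivative, $\phi(t,\ell_jt)=\psi_j''(t)$ for some $\psi_j\in C_c^\infty((0,\infty))$, and
$$
6\int\psi_j(t)t^{-4}dt=\int\phi(t,\ell_jt)t^{-2}dt=c_g\int(1-\ell_j\cdot\omega)b(\omega)\,d\omega .
$$
By Lemma \ref{lem:scale}, $T$ times the last integral of the previous paragraph tends to
$$
\frac{\mu_j'(\lambda_j^\infty)^2\,\Phi_j}{6\gamma_j\|\Lambda W\|_2^2}\,c_g\int(1-\ell_j\cdot\omega)b(\omega)\,d\omega .
$$
As $\mu_j'(\lambda)^2=4\lambda^2\gamma_j^{-2}\|W\|_2^4$ and $\Phi_j=\gamma_j^4\sum_{k\neq j}U_k(\gamma_j,\gamma_j\ell_j)$, summing over $j$ gives the second term of \eqref{defA}.
\end{proof}

\section{Absence of cancellation}\label{sec:sign}

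\begin{proof}[Proof of Proposition \ref{pr:nonzero}]
If all the signs are $+1$, then $S_0=(\sum U_j)^p-\sum U_j^p>0$. The second term of \eqref{defA} is nonnegative, so $\A>0$. If all the signs are $-1$, then $\A<0$. There remains the case of two solitons of opposite signs, in which $F$ is odd.

\medskip\noindent\textbf{Step 1.} \emph{Reduction to one variable.} Both terms of \eqref{defA} extend to functions of the null vector $(1,\omega)$ which are homogeneous of degree one and Lorentz covariant. For the first term this is because it is the integral of $S_0$ against the Dirac mass $\delta_0(1-t+x\cdot\omega)$. Applying a Lorentz transformation, and changing $u$ into $-u$ if necessary, we may assume that $\ell_1=-\ell_2=\tanh\theta\;\mathbf e_1$ with $\theta>0$, and that
$$
U_1=\alpha_1\big(z_1^2+|x'|^2\big)^{1-\frac N2},\qquad U_2=-\alpha_2\big(z_2^2+|x'|^2\big)^{1-\frac N2},\qquad\alpha_1\geq\alpha_2>0 .
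$$
Here $x=(x_1,x')$, $z_1=x_1\cosh\theta-t\sinh\theta$ and $z_2=x_1\cosh\theta+t\sinh\theta$. By strict superadditivity of $s\mapsto s^p$, the function $S_0$ has the sign of $|U_2|-U_1$.

Let $\bar S(z_1,z_2)=\int S_0\,dx'$. It is even in each variable and homogeneous of degree $-3$. We have
$$
t\mp x_1=\frac{e^{\mp\theta}z_2-e^{\pm\theta}z_1}{\sinh2\theta}.
$$
We pass to polar coordinates in the $(z_1,z_2)$ plane, as in \eqref{polar}, and sum over the four quadrants. This gives
$$
\A(\pm\mathbf e_1)=\int_{[0,\pi/2]}m_\pm\,d\nu,\qquad m_\pm(\varphi)=\max\big(e^{\pm\theta}\sin\varphi,\ e^{\mp\theta}\cos\varphi\big),
$$
where $\nu$ has density $c\,\bar S(\sin\varphi,\cos\varphi)$ with $c>0$. When $N=6$, $\nu$ has in addition a negative atom at $0$ and a positive atom at $\pi/2$. They represent the second term of \eqref{defA}, because for $\omega=\pm\mathbf e_1$,
$$
\gamma_1(1-\ell_1\cdot\omega)=m_\pm(0),\qquad\gamma_2(1-\ell_2\cdot\omega)=m_\pm(\pi/2).
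$$

\medskip\noindent\textbf{Step 2.} \emph{The measure $\nu$ changes sign at most once.} If $0<\varphi<\pi/4$, then $U_1>|U_2|$ for all $x'$, so $\bar S<0$. If $\varphi>\pi/4$, we normalise $z_1^2-z_2^2=1$. The quantity $X=z_2^2$ is then a decreasing function of $\varphi$. In the variable $Z=z_2^2+|x'|^2$,
$$
\bar S=c\int_0^\infty s(Z)\,(Z-X)_+^{\frac{N-3}2}dZ,
$$
where $s(Z)$ does not depend on $X$ and has the sign of $\alpha_2Z^{1-N/2}-\alpha_1(Z+1)^{1-N/2}$. Thus $s>0$ on $(0,Z_*)$ and $s<0$ on $(Z_*,\infty)$, for some $Z_*\in(0,\infty]$.

If $Z_*=\infty$, then $\bar S>0$ for all $X$. Otherwise $\bar S<0$ for $X\geq Z_*$. For $X<Z_*$, the ratio $(Z-X)_+/(Z_*-X)$ is nonincreasing in $X$ when $Z<Z_*$ and increasing in $X$ when $Z>Z_*$. Hence $(Z_*-X)^{-\frac{N-3}2}\bar S$ is decreasing in $X$. (This is the usual variation diminishing argument \cite{Karlin}.) In all cases there is $\varphi_*\in[\pi/4,\pi/2]$ such that $\nu\leq0$ on $[0,\varphi_*)$ and $\nu\geq0$ on $(\varphi_*,\pi/2]$.

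\medskip\noindent\textbf{Step 3.} \emph{Conclusion.} The ratio $\varrho=m_+/m_-$ is nondecreasing, and $\varrho<1\leq\varrho(\varphi_*)$ on $[0,\pi/4)$. Therefore
$$
\A(\mathbf e_1)-\varrho(\varphi_*)\A(-\mathbf e_1)=\int\big(\varrho-\varrho(\varphi_*)\big)m_-\,d\nu>0,
$$
and $\A(\mathbf e_1)$, $\A(-\mathbf e_1)$ cannot both vanish.
\end{proof}

\appendix

\section{Construction of the multiplier}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:chi}]
If $|\chi|\leq\ell_*$, then $h\geq\frac{1-\ell_*}2(v^2+|w|^2)$. It thus suffices to obtain $\mathfrak q\leq2h+O(\epsilon)(v^2+|w|^2)$ for arbitrarily small $\epsilon>0$. We first construct $\chi$ and a scalar function $c$ such that
\begin{equation}\label{goal}
w\cdot D(w+zv)+c\,(v^2-|w|^2)\leq2h+O(\epsilon)(v^2+|w|^2).
\end{equation}

Start from $\chi^0(z)=z\min(1,\ell_*/|z|)$, with $c^0=\frac12$ for $|z|<\ell_*$ and $c^0=0$ otherwise. For $|z|<\ell_*$, the left-hand side of \eqref{goal} equals $h$. For $|z|>\ell_*$, it equals $\frac{\ell_*}{|z|}|w^\perp|^2\leq2h$, where $w^\perp$ is the component of $w$ orthogonal to $z$.

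Let $\chi$ and $c$ be the convolutions of $\chi^0$ and $c^0$ with an even mollifier at scale $\epsilon$. The inequality is linear in $(\chi,D,c)$, and $D\chi^0$ is bounded, so \eqref{goal} holds. We still have $\chi=z$ and $c=\frac12$ for $|z|<\ell_*-\epsilon$. At infinity, $D=O(|z|^{-1})$.

Next we modify these functions in each ball $B(\ell_j,\epsilon)$. Take a smooth $\psi$ with values in $[0,1]$, equal to $0$ near $\ell_j$ and to $1$ near the boundary of the ball, such that $|z-\ell_j||\nabla\psi|\leq\epsilon$. A logarithmic cut-off has these properties. In this ball, set
$$
\chi=\ell_j+\psi(z)(z-\ell_j),\qquad c=\psi/2 .
$$
Then $D=\psi I+O(\epsilon)$ and $\chi=z+O(\epsilon)$. The left-hand side of \eqref{goal} is $\psi h+O(\epsilon)(v^2+|w|^2)$, so \eqref{goal} persists.

Finally, let $\kappa$ be the product of $\frac12\tr D-c$ by a cut-off equal to $1$ for $|z|\leq1/\epsilon$. For $|z|\geq1/\epsilon$ we have $c=0$ and $\tr D=O(\epsilon)$. Hence $\frac12\tr D-\kappa=c+O(\epsilon)$ everywhere, which completes the proof.
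\end{proof}

\begin{thebibliography}{99}

\bibitem{BCLPZ} A. Bulut, M. Czubak, D. Li, N. Pavlovi\'c, X. Zhang, \emph{Stability and unconditional uniqueness of solutions for energy critical wave equations in high dimensions}, Comm. Partial Differential Equations 38 (2013).

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989).

\bibitem{CDKM} C. Collot, T. Duyckaerts, C. Kenig, F. Merle, \emph{On channels of energy for the radial linearised energy critical wave equation in the degenerate case}, Int. Math. Res. Not. (2023), no. 24, 21015--21067.

\bibitem{CDKM6} C. Collot, T. Duyckaerts, C. Kenig, F. Merle, \emph{Soliton resolution for the radial quadratic wave equation in six space dimensions}, Vietnam J. Math. 52 (2024).

\bibitem{CKS} R. C\^ote, C. Kenig, W. Schlag, \emph{Energy partition for the linear radial wave equation}, Math. Ann. 358 (2014).

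\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).

\bibitem{CM} R. C\^ote, C. Mu\~noz, \emph{Multi-solitons for nonlinear Klein--Gordon equations}, Forum Math. Sigma 2 (2014).

\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel, F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).

\bibitem{DKM13} T. Duyckaerts, C. Kenig, F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).

\bibitem{DKM21} T. Duyckaerts, C. Kenig, F. Merle, \emph{Decay estimates for nonradiative solutions of the energy-critical focusing wave equation}, J. Geom. Anal. 31 (2021).

\bibitem{DKM23} T. Duyckaerts, C. Kenig, F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023).

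\bibitem{DM} T. Duyckaerts, F. Merle, \emph{Dynamics of threshold solutions for energy-critical wave equation}, Int. Math. Res. Pap. (2008).

\bibitem{Fr} F. G. Friedlander, \emph{Radiation fields and hyperbolic scattering theory}, Math. Proc. Cambridge Philos. Soc. 88 (1980).

\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).

\bibitem{Karlin} S. Karlin, \emph{Total positivity}, Stanford University Press, 1968.

\bibitem{MM16} Y. Martel, F. Merle, \emph{Construction of multi-solitons for the energy-critical wave equation in dimension 5}, Arch. Ration. Mech. Anal. 222 (2016).

\bibitem{MM18} Y. Martel, F. Merle, \emph{Inelasticity of soliton collisions for the 5D energy critical wave equation}, Invent. Math. 214 (2018).

\bibitem{MM25} Y. Martel, F. Merle, \emph{Existence of multi-solitons with any parameters for the 5D energy critical wave equation}, preprint (2025).

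\bibitem{Rey} O. Rey, \emph{The role of the Green's function in a non-linear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990).

\bibitem{Yuan} X. Yuan, \emph{On multi-solitons for the energy-critical wave equation in dimension 5}, Nonlinearity 32 (2019).

\end{thebibliography}

\end{document}
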